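\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\def\AA{{\mathbb A}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\newcommand{\Na}{N_{\rm aff}}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Sharp affine dimension growth]{Sharp forms of affine dimension growth in degree at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11D45, 14G05; Secondary 11G35, 14J26}
\keywords{Dimension growth, determinant method, integral points of bounded height, ruled surfaces}

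\begin{document}

\begin{abstract}
We study the largest possible number of integral points of height at most $B$ on an irreducible hypersurface of degree $d\ge4$ in $\AA^n_\QQ$ which is not a cylinder over a curve. When the top degree part of the equation has no rational factor of degree at most two, we prove the bound $c(n)d^2B^{n-2}$, which is optimal in $d$ and $B$ simultaneously. When only linear factors are excluded, our bound has an extra factor $\log\log B$, and with no condition it has an extra factor of the size of the divisor function. We show that neither factor can be avoided.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper brings the uniform dimension growth bounds for affine hypersurfaces of degree at least four over $\QQ$ into their sharp form.

The subject starts with a projective question. The dimension growth conjecture of Heath-Brown and Serre, in its uniform version, predicts that an integral variety $X\subset\PP^n_\QQ$ of degree $d\ge2$ has $O_{n,d,\varepsilon}(B^{\dim X+\varepsilon})$ rational points of height at most $B$. After \cite{HB02,BHS}, it was proved for $d\ge4$ by Salberger \cite{Sal}, and the remaining case $d=3$ is the subject of a recent preprint of Huang and Liu \cite{HL}. For $d\ge4$ the proof passes through a stronger statement on affine hypersurfaces, which is our topic.

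For a variety $X\subset\AA^n$, let $\Na(X,B)$ be the number of points of $X$ in $\ZZ^n\cap[-B,B]^n$. For a polynomial $f$ of degree $d$, put $\Na(f,B)=\Na(V(f),B)$ and let $f_d$ be its homogeneous part of degree $d$. We use the terminology of Cluckers, D\`ebes, Hendel, Nguyen and Vermeulen \cite{CDHNV}.

\begin{defn}
A polynomial over $\QQ$ is \emph{NCC} (not cylindrical over a curve) if it is not a polynomial in two rational linear forms. It is \emph{$r$-irreducible} if all its irreducible factors over $\QQ$ have degree greater than $r$.
\end{defn}

Let $f$ be irreducible and NCC, of degree $d\ge4$. Building on \cite{CCDN}, Theorem 1.5 of \cite{CDHNV} gives, for some $\kappa=\kappa(n)$,
\begin{align*}
\Na(f,B)&\ll_n d^7B^{n-2}&&\text{if $f_d$ is $2$-irreducible and $d\ge5$},\\
\Na(f,B)&\ll_n d^7B^{n-2}(\log B)^{\kappa}&&\text{if $f_d$ is $1$-irreducible}.
\end{align*}
Two refinements are known, each with a loss in $B$. Binyamini, Cluckers and Kato \cite[Theorem 5]{BCK} obtain $d^2$ in place of $d^7$, together with a power of $\log B$; see also \cite[Remark 4.2]{CDHNV}. Vermeulen \cite{Ver} needs no condition on $f_d$, and obtains $O_{n,d,\varepsilon}(B^{n-2+\varepsilon})$.

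\subsection{Sharp affine dimension growth}

Our main result improves all of these bounds.

\begin{thm}[Sharp affine dimension growth]\label{thm:main}
Let $n\ge3$ and $d\ge4$. There are constants $c=c(n)$ and $c'=c'(n,d)$ such that every $f\in\ZZ[x_1,\dots,x_n]$ of degree $d$ which is irreducible over $\QQ$ and NCC satisfies, for all $B\ge3$,
\begin{align}
\Na(f,B)&\le c\,d^2B^{n-2}&&\text{if $f_d$ is $2$-irreducible},\label{eq:1}\\
\Na(f,B)&\le c\,(d^2+d\log\log B)B^{n-2}&&\text{if $f_d$ is $1$-irreducible},\label{eq:2}\\
\Na(f,B)&\le B^{\,n-2+c'/\log\log B}&&\text{in all cases}.\label{eq:3}
\end{align}
\end{thm}

Thus the exponent of $d$ drops to $2$ at no cost in $B$, and the logarithmic factor disappears for quartics. The three cases really do behave differently.

\begin{thm}[Lower bounds]\label{thm:lower}
Let $n\ge3$ and $d\ge4$. In each of the following cases there is an absolutely irreducible NCC polynomial $f\in\ZZ[x_1,\dots,x_n]$ of degree $d$, depending on $B$, with the stated properties.
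\begin{enumerate}
\item For $B\ge d$: the form $f_d$ is absolutely irreducible, and $\Na(f,B)\gg d^2B^{n-2}$.
\item For $B\ge B_0(d)$: the form $f_d$ is $1$-irreducible, and $\Na(f,B)\gg B^{n-2}\log\log B$.
\item For $B\ge B_0(d)$: one has $\Na(f,B)\ge B^{\,n-2+c(d)/\log\log B}$, with $c(d)>0$.
\end{enumerate}
\end{thm}

So \eqref{eq:1} is optimal for all $B\ge d$. For each fixed $d$, the bounds \eqref{eq:2} and \eqref{eq:3} are optimal up to the values of $c$ and $c'$.

\begin{remark}
Applied to affine cones, our results give the bound $c(n)d^2B^{\dim X}$ for integral hypersurfaces $X\subset\PP^n_\QQ$ of degree $d\ge4$. This improves \cite[Theorem 1.2]{CDHNV}. In the projective setting $d^2$ is not expected to be optimal; see \cite{CG,Deh}.
\end{remark}

\subsection{A geometric condition}

The hypotheses on $f_d$ serve only to exclude certain ruled hypersurfaces.

\begin{defn}\label{def:type}
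Let $Y\subset\AA^3$ be a geometrically irreducible surface of degree at least $3$ in characteristic zero. If $Y$ is not ruled by lines, its \emph{type} is $\tau(Y)=\infty$. If it is ruled, a general point lies on exactly one line, and the directions of these lines are dense in a point or an irreducible curve of $\PP^2$. Then $\tau(Y)$ is $0$ in the first case and the degree of the curve in the second.

For an absolutely irreducible $f\in\QQ[x_1,\dots,x_n]$ of degree at least $3$, let $\tau(f)$ be the type of the section of $V(f)$ by the generic affine $3$-plane. This section is geometrically irreducible by Bertini's theorem.
\end{defn}

\begin{thm}\label{thm:type}
Let $n\ge3$, and let $f\in\ZZ[x_1,\dots,x_n]$ be absolutely irreducible of degree $d\ge4$. Then \eqref{eq:1} holds if $\tau(f)\ge3$, \eqref{eq:2} holds if $\tau(f)\ge2$, and \eqref{eq:3} holds if $\tau(f)\ge1$.
\end{thm}

By Lemma \ref{lem:type}, one has $\tau(f)>r$ whenever $f_d$ has an absolutely irreducible factor of degree greater than $r\ge1$. Hence Theorem \ref{thm:type} also sharpens, over $\QQ$, the last theorem of \cite{CDHNV}, which was inspired by work of Salberger.

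\subsection{Methods and remaining cases}

We work with Heath-Brown's $p$-adic determinant method \cite{HB02} and its global version due to Salberger \cite{Sal} and Walsh \cite{Wal}. To avoid logarithmic losses, we construct an auxiliary polynomial with rational coefficients whose derivatives have small height at the points being counted. Suitable Wronskians are then units, at half of these points, modulo a prime not much larger than the degree of the polynomial. We count the points in each residue class of that prime.

Integer-valued polynomials and Wronskians were used for curves, at the real place, by Binyamini, Cluckers and Novikov \cite{BCN}. Counting lines by their directions goes back to \cite{BHS}, and rulings appear in \cite{CDHNV,Ver}. We use the flecnode polynomial as Guth and Katz do in \cite{GK}.

We do not improve the case $d=3$ of \cite{CDHNV}. There the auxiliary curve has degree about $B^{1/\sqrt3}$, whose square exceeds $B$, and we do not know whether \eqref{eq:1} holds. We also leave open the extension to other global fields, and whether $d\log\log B$ can be replaced by $\log\log B$ in \eqref{eq:2}.

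\subsection*{Notation}
Implied constants are absolute unless stated otherwise. We write $H$ for the usual height of a rational number or of a rational point of projective space. The height of an integral point of affine space is its sup norm. For a polynomial $f$, we let $\|f\|$ be the largest absolute value of a coefficient. Given derivations $\xi_1,\xi_2$, the symbol $\xi^\alpha$ denotes a composition of $|\alpha|$ of them. A line with direction $v$ \emph{osculates} $V(f)$ at $P$ if $t^4$ divides $f(P+tv)$.

\section{Preliminaries}

By the Schwartz--Zippel bound, a variety of pure dimension $m$ and degree $\delta$ has at most $\delta(2B+1)^m$ integral points of height at most $B$. Likewise, a non-zero polynomial of degree $\delta$ in $r$ variables has at most $\delta p^{r-1}$ zeros over $\FF_p$. In particular, if $f$ is irreducible of degree $d$ and does not divide $g$, then
\begin{equation}\label{eq:SZ}
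\Na(V(f,g),B)\le d\,\deg g\,(2B+1)^{n-2}.
\end{equation}
We quote three results of the determinant method.

\begin{prop}[{\cite[Proposition 4.2.1]{CCDN}, \cite[Proposition 2.1]{CDHNV}}]\label{prop:aux}
Let $f\in\ZZ[x,y,z]$ be primitive and irreducible of degree $d$. Its integral zeros of height at most $B$ are zeros of a polynomial of degree $O(d^{5/2}B^{1/\sqrt d}(d+\log B))$ which is not divisible by $f$.
\end{prop}

\begin{thm}[{\cite{BCN}, see also \cite{BCK}}]\label{thm:curves}
There is an absolute constant $\kappa$ such that the following holds for $B\ge2$. An irreducible curve of degree $\delta$ in $\AA^3_\QQ$ has $O(\delta^2B^{1/\delta}(\log B)^\kappa)$ integral points of height at most $B$. An irreducible curve of degree $\delta$ in $\PP^3_\QQ$ has $O(\delta^2B^{2/\delta}(\log B)^\kappa)$ rational points of height at most $B$.
\end{thm}

\begin{thm}[{a case of \cite[Theorem 1.2]{Wal}}]\label{thm:walsh}
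The conic defined by a primitive irreducible ternary quadratic form $Q$ has $O(1+B\|Q\|^{-1/5})$ rational points of height at most $B$.
\end{thm}

We also use the following consequence of Cramer's rule, as in \cite[Theorem 4]{HB02}.

\begin{lem}\label{lem:cramer}
Let $F$ be a primitive polynomial of degree $\delta$ in $r\le3$ variables, vanishing on a set of rational points whose coordinates have height at most $B$, where $B\ge2$. Suppose that every polynomial of degree at most $\delta$ vanishing on this set is a multiple of $F$. Then $\log\|F\|\ll\delta^{r+1}\log B$.
\end{lem}

By B\'ezout's theorem, the hypothesis holds if $r=2$, $F$ is irreducible and the set has more than $\delta^2$ points. The next two lemmas are also standard.

\begin{lem}\label{lem:wronski}
Let $K$ be a field with derivations $\xi_1,\xi_2$, and let $m_1,\dots,m_s\in K$ be linearly independent over their common field of constants. Then $\det(\xi^{\alpha_i}m_j)\ne0$ for some $\alpha_1,\dots,\alpha_s$ with $|\alpha_i|<s$.
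\end{lem}

\begin{proof}
Let $E_j\subset K^s$ be the span of the vectors $\xi^\alpha(m_1,\dots,m_s)$ with $|\alpha|\le j$. These spaces increase strictly until they stabilize, so $E_{s-1}$ is stable under the derivations. Its reduced echelon basis therefore has constant entries. If $E_{s-1}\ne K^s$, this gives a linear relation among the $m_j$ with constant coefficients.
\end{proof}

We call such a determinant a \emph{Wronskian} of $m_1,\dots,m_s$.

\begin{lem}\label{lem:local}
For each $J\ge1$ there is $k(J)$ with the following property. Let $r\in\{2,3\}$, $B\ge2$, and let $p>\max(J,B^{1/100})$ be prime. Let $T\subset(p\ZZ)^r\cap[-2B,2B]^r$ consist of zeros of a series $\psi\in\ZZ_p[[u_1,\dots,u_r]]$ whose reduction modulo $p$ has order at most $J$. Then a non-zero integral polynomial of degree at most $k(J)$ vanishes on $T$.
\end{lem}

\begin{proof}
We apply the Weierstrass division theorem after a change of variables in ${\rm GL}_r(\ZZ_p)$. It shows that every integral polynomial agrees on $T$ with a series over $\ZZ_p$ in the monomials of degree less than $J$ in $u_r$. At most $Jj^{r-1}$ of these monomials have total degree less than $j$, and the others are divisible by $p^j$ on $T$. So the determinant of $s$ integral polynomials evaluated at $s$ points of $T$ has $p$-adic order at least $\frac s2\lfloor(s/2J)^{1/(r-1)}\rfloor$.

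Take the $s=\binom{k+r}{r}$ monomials of degree at most $k$ in the original variables, with $k$ large. The order is then $\gg_J sk^{3/2}$, while the determinant is an integer of size at most $s!(2B)^{ks}$. Hence every such determinant vanishes once $k$ is large in terms of $J$.
\end{proof}

For quartic surfaces we need a bound on conics with no logarithm.

\begin{lem}\label{lem:conic}
Let $\Gamma\subset\AA^3$ be an irreducible curve over $\overline\QQ$ of degree $\delta\ge2$. Then $\Na(\Gamma,B)\ll_\delta B^{1/2}$ for $B\ge2$.
\end{lem}

\begin{proof}
If $\Gamma$ is not defined over $\QQ$, its rational points also lie on a conjugate curve, so there are at most $\delta^2$ of them. By Theorem \ref{thm:curves} we may thus assume that $\Gamma$ is a conic over $\QQ$. After a coordinate projection it lies in $\AA^2$. By Lemma \ref{lem:cramer} and a translation, we may assume that it contains the origin and has coefficients of size $B^{O(1)}$. If its quadratic part is non-degenerate, it has $O_\varepsilon(B^\varepsilon)$ points by \cite[Theorem 3]{HB97}.

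Otherwise, in suitable coordinates $u,w$ on $\ZZ^2$, its equation is $Mw=u(au+b)$, with $M\ge1$, $a\ne0$ and $\gcd(M,a,b)=1$. On $\Gamma$, one of the original coordinates is a quadratic polynomial in $u$ with leading coefficient of size at least $1/M$. This confines $u$ to two intervals of length $O(\sqrt{MB})$.

Let $p^k$ exactly divide $M$, and consider the solutions of $p^k\mid u(au+b)$. If $p\mid a$ or $2\ord_pb\ge k$, they lie in one class modulo $p^{\lceil k/2\rceil}$. Otherwise they lie in two classes modulo $p^j$, where $j=k-\ord_pb\ge(k+1)/2$. As $2/\sqrt p<1$ for $p\ge5$, the integer $u$ lies in $O_\varepsilon(M^\varepsilon)$ residue classes of total density $O(M^{-1/2})$. This leaves $O_\varepsilon(M^\varepsilon+B^{1/2})$ values.
\end{proof}

Finally we recall some classical geometry; see \cite{Kol} or \cite[Section 3]{GK}.

\begin{prop}[Monge, Salmon, Cayley]\label{prop:ruled}
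Let $Y\subset\AA^3_k$ be a geometrically irreducible surface of degree $d\ge3$, where $k$ has characteristic zero. Every line osculating $Y$ at its geometric generic point lies on $Y$, and there is at most one such line.

If there is one, the lines through general points of $Y$ are dense in a geometrically irreducible projective curve $C$ in the Grassmannian, defined over $k$. The members of $C$ cover the projective closure of $Y$, and $C$ has degree $d$ in the Pl\"ucker embedding.
\end{prop}

We call $C$ the \emph{ruling} of $Y$. Since the first assertion is often stated in a weaker form, we recall its proof. Write $Y$ locally as the graph of $\phi$, and let $\gamma$ be an integral curve of a field of osculating directions. Differentiating $\phi''(\gamma',\gamma')=0$ and using $\phi'''(\gamma',\gamma',\gamma')=0$ gives $\phi''(\gamma',\gamma'')=0$. If $\phi''$ is non-degenerate, then $\gamma''$ is parallel to $\gamma'$, and $\gamma$ lifts to a line. If $\phi''$ is degenerate, then $Y$ is developable and $\gamma'$ is the direction of its ruling.

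\section{Affine dimension growth}

We first count points on surfaces away from osculating lines, then on the lines of a ruling. Theorems \ref{thm:main} and \ref{thm:type} follow by cutting with parallel $3$-planes.

\subsection{The case of surfaces}

\begin{prop}\label{prop:surface}
Let $Y=V(f)\subset\AA^3_\QQ$ be geometrically irreducible of degree $d\ge4$, and let $B\ge2$. Let $S$ be the set of integral points of $Y$ of height at most $B$ at which no line with a rational direction of height at most $2B$ osculates $Y$. Then $\#S\ll d^2B$.
\end{prop}

We take $f$ primitive. A line on $Y$ contains at most one point of $S$. Since $\#S\le d(2B+1)^2$, we may assume that $B$ and $L:=B/d$ exceed any given constant. There are three ranges of $d$, and the first is handled as in \cite[Proposition 3.1]{CDHNV}.

\begin{proof}[Proof of Proposition \ref{prop:surface} for $5\le d\le B^{1/100}$]
By Proposition \ref{prop:aux}, the set $S$ lies on a curve in $Y$ of degree $\ll d^{9/2}B^{1/\sqrt5}\log B\ll B^{0.493}$. Consider a component of degree $\delta\ge2$. Treating $\delta\le\log B$ and $\delta>\log B$ separately, we get $\delta B^{1/\delta}\ll B^{1/2}\log B$. By Theorem \ref{thm:curves}, the component has $O(\delta B^{1/2}(\log B)^{\kappa+1})$ points in $S$. This also holds for lines. Summing over the components gives $\#S\ll B$.
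\end{proof}

\subsection{Surfaces of large degree}

When $d$ is close to $B$ we can afford a power of $\log L$, but not of $\log B$. This is why we use integer-valued polynomials.

\begin{proof}[Proof of Proposition \ref{prop:surface} for $d>B^{1/100}$]
Note that $d$ is large, since $B$ is.

\emph{Step 1: an equation of small height.} Let $\mathcal M$ be the lattice with basis $\binom xi\binom yj\binom zl$, where $i+j+l\le6d$. On $S$ these polynomials take integer values of size at most $\binom{3\lfloor B\rfloor+6d}{6d}\le L^{O(d)}$. The rank of $\mathcal M$ is $(2d+1)\binom{6d+2}2$. As $S\subset Y$, vanishing on $S$ imposes at most
\[
\binom{6d+3}3-\binom{5d+3}3\le d\binom{6d+2}2
\]
independent conditions. By Siegel's lemma, some non-zero $g\in\mathcal M$ with coordinates of size $L^{O(d)}$ vanishes on $S$.

If $f\nmid g$, we are done by \eqref{eq:SZ}. Otherwise let $f^e$ exactly divide $g$, so that $1\le e\le6$. We may assume that $f_z\ne0$. Then $f$ exactly divides $G=\partial_z^{e-1}g$, and $f\nmid G_z$. The coefficients of $G$ are $p$-integral for $p>6d$.

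Let $K$ be the least common multiple of $1,\dots,6d$, so that $\log K\ll d$. On polynomials we have $\partial_x=\sum_{j\ge1}(-1)^{j-1}\nabla^j/j$, where the difference operator $\nabla$ sends $\binom xi$ to $\binom x{i-1}$. Hence $K\partial_x$ preserves $\mathcal M$ and enlarges coordinates by a factor at most $L^{O(d)}$, and the same holds for $y$ and $z$. Call a rational number \emph{small} if it has the form $a/K^j$ with $a\in\ZZ$, $|a|\le L^{O(d)}$ and $0\le j\ll1$. Then the derivatives of $G$ of bounded order take small values on $S$. So do $x,y,z$, since $B=dL$.

\emph{Step 2: choice of a prime.} The derivations $\xi_1=G_z\partial_x-G_x\partial_z$ and $\xi_2=G_z\partial_y-G_y\partial_z$ are tangent to $Y$. Let $m_1,\dots,m_s$ be the monomials of degree at most $k(1)$, with $k(1)$ from Lemma \ref{lem:local}. They are linearly independent on $Y$, as $d>k(1)$. By Lemma \ref{lem:wronski}, some polynomial
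\[
W=G_z\det(\xi^{\alpha_i}m_j),\qquad|\alpha_i|<s,
\]
is not divisible by $f$. Its degree is $O(d)$, so by \eqref{eq:SZ} we may remove its zeros from $S$. Its values on $S$ are small.

Let $P\in S$, and let $v\in\ZZ^3$ be primitive with $H(v)\le L^{1/4}$. Let $a(P,v)$ be the first non-zero coefficient of $G(P+tv)\in\QQ[t]$. Since $G_z(P)\ne0$, the polynomial $G/f$ does not vanish at $P$. By the definition of $S$, the coefficient $a(P,v)$ therefore occurs in degree at most $3$. In particular it is small.

Call a prime $p>6d$ \emph{bad for $P$} if $\ord_pW(P)>0$, or if $\ord_pa(P,v)\ge L^{3/4}$ for some $v$ as above. There are $O(L^{3/4})$ vectors $v$, so $\sum_{p\text{ bad}}\log p\ll d\log L$. By Chebyshev's estimate and averaging, there is a prime $p$ with
\[
6d<p\ll d\log L
\]
which is bad for at most half of the points of $S$. We discard those points.

\emph{Step 3: counting in a residue class.} Let $T$ be the set of remaining points in one class modulo $p$, and let $P_0\in T$. We claim that $\#T\ll L^{3/4}$.

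Since $G_z(P_0)$ is a $p$-adic unit, Lemma \ref{lem:local} applies to $G(P_0+u)$ with $J=1$. It gives a primitive polynomial $h$ of degree at most $k(1)$ vanishing on $T$. Moreover $T-P_0$ lies on the graph $u_3=\phi(u_1,u_2)$ of the series over $\ZZ_p$ which solves $G(P_0+u)=0$. On this graph $\xi_i$ acts as $G_z\,\partial/\partial u_i$. The reduction of $h(P_0+(u_1,u_2,\phi))$ has order less than $s$. Indeed, otherwise $p$ would divide $\xi^{\alpha}h(P_0)$ for all $|\alpha|<s$, and hence $W(P_0)$.

By Lemma \ref{lem:local} again, the projection of $(T-P_0)/p$ to the first two coordinates lies on a curve of bounded degree. This projection is injective, with image in $[-L,L]^2$. By Lemma \ref{lem:conic}, the non-linear components account for $O(L^{1/2})$ points. The points of $T$ over a linear component have the form $P_1+(bt,b't,u)$, where $P_1\in T$ and the coprime integers $b,b'$ are fixed, and $t,u\in p\ZZ\cap[-2B,2B]$. We apply Lemma \ref{lem:local} to $G(P_1+(bt,b't,u))$ with $J=1$, and then Lemma \ref{lem:conic}. Altogether, all but $O(L^{1/2})$ points of $T$ lie on $O(1)$ lines.

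Suppose that a line with primitive direction $v$ contains $\nu\ge2$ points $P+t_iv$ of $T$, where $P\in T$. Then $t_i\in p\ZZ$. If $H(v)>L^{1/4}$, this gives $\nu\ll L^{3/4}$. Otherwise we use that $\prod_i(t-t_i)$ divides $G(P+tv)$ in $\ZZ_p[t]$, whence
\[
\nu-3\le\ord_pa(P,v)<L^{3/4}.
\]
This proves the claim.

Since $f$ has at most $dp^2$ zeros modulo $p$, the number of remaining points is
\[
\ll dp^2L^{3/4}\ll d^3L^{3/4}(\log L)^2\ll d^3L=d^2B.\qedhere
\]
\end{proof}

\subsection{Quartic surfaces}

Now let $d=4$. The auxiliary curve will have degree about $B^{1/2}$, so we can lose only constant factors. By Lemma \ref{lem:conic},
\begin{equation}\label{eq:lowdeg}
\#(S\cap\Gamma)\ll B^{1/2}\quad\text{for every irreducible curve $\Gamma\subset Y$ of degree at most $40$.}
\end{equation}
This property is preserved by linear changes of coordinates, and we will not use the definition of $S$ again.

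By \eqref{eq:SZ} and Lemma \ref{lem:cramer}, we may assume that $\|f\|\le B^{O(1)}$. After a bounded unimodular change of coordinates, which enlarges $B$ by a constant factor, the coefficient $a_0$ of $z^4$ is non-zero. We take $a_0z$ as the new third coordinate and multiply $f$ by $a_0^3$. Now $f\in\ZZ[x,y,z]$ is monic of degree $4$ in $z$, with $\|f\|\le B^{O(1)}$. On $S$ we have $|x|,|y|\le B$ and $|z|\le B^{O(1)}$. By \eqref{eq:SZ}, we may assume that $f_z$ has no zero on $S$.

Let $R=\ZZ[x,y,z]/(f)$, with the derivations $\xi_1=f_z\partial_x-f_x\partial_z$ and $\xi_2=f_z\partial_y-f_y\partial_z$. Let $R_D\subset R$ be the lattice with basis $x^iy^jz^l$, where $l\le3$ and $i+j+l\le D$. It has rank $2D^2+2$ for $D\ge1$, and $R_DR_{D'}\subset R_{D+D'}$.

Omitting the primes of bad reduction would cost a power of $\log B$. The next lemma shows that each prime either behaves like a good one or gives a much larger gain.

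\begin{lem}\label{lem:dichotomy}
For each prime $p\ge5$ one of the following holds, and {\rm(A)} holds if $f$ is irreducible modulo $p$.
\begin{enumerate}
\item[(A)] For each $a\ge1$ there is an ideal $I\subset R$ of index $p^b$, with $b\le(p^2+O(p^{3/2}))\binom{a+2}3$, such that $\ord_p\xi^\alpha g(P)\ge a-|\alpha|$ for all $g\in I$, $P\in S$ and $\alpha$.
\item[(B)] The set $S$ is a union of at most four subsets $S'$ with the following property. For each $D\ge100$ there is a $\ZZ_{(p)}$-lattice $\Lambda_p\subset R_D\otimes\QQ$, containing $R_D\otimes\ZZ_{(p)}$ with index at least $p^{D^3/100}$, such that $(pf_z(P)^2)^{|\alpha|}\xi^\alpha g(P)\in\ZZ_{(p)}$ for all $g\in\Lambda_p$, $P\in S'$ and $\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\fv_1,\dots,\fv_r$ be the extensions to $\QQ(Y)$ of the $p$-adic Gauss valuation of $\QQ(x,y)$, normalized by $\fv_i(p)=1$. Let $e_i$ be their ramification indices and $k_i$ their residue fields. Then $\sum_ie_i[k_i:\FF_p(x,y)]\le4$.

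An element $u\in R\otimes\QQ$ is integral over $\ZZ_{(p)}[x,y]$ if and only if $\fv_i(u)\ge0$ for all $i$. In that case $u$ is $p$-integral on $S$, and $f_zu\in R\otimes\ZZ_{(p)}$ by Euler's formula for the trace dual. Hence the integral elements of $R_{10}\otimes\QQ$ form a free $\ZZ_{(p)}$-module $A$ of rank $202$. The $j$-th coefficient of the characteristic polynomial of an element of $A$ has degree at most $10j$ in $x,y$.

Let $k\subset k_i$ be an extension of $\FF_p(x,y)$ of degree $e$. We claim that
\begin{equation}\label{eq:66}
\text{the image of $A$ in $k_i$ meets $k$ in a space of dimension at most $66e$.}
\end{equation}
Indeed, this space consists of sections of $\mathcal O(10)$ on the normalization of $\PP^2_{\FF_p}$ in $k$, which is a separable cover as $p\ge5$. Over $\overline\FF_p$, choose an unramified fibre. Vanishing to order at least $11$ at its $e$ points imposes at most $66e$ conditions. For a section satisfying them, the $j$-th coefficient of the characteristic polynomial has degree at most $10j$ and a zero of order at least $11j$. So the section is zero, which proves \eqref{eq:66}.

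\emph{Case 1: $[k_1:\FF_p(x,y)]=4$.} This includes the case where $f$ is irreducible modulo $p$. Here $r=e_1=1$, so $A/pA$ embeds in $k_1$. There are at most four fields $k$ with $\FF_p(x,y)\subset k\subsetneq k_1$, and by \eqref{eq:66} each meets $A/pA$ in a proper subspace. As $p\ge5$, some $w\in A$ reduces to a generator of $k_1$. Its characteristic polynomial $m(x,y,\zeta)$ has bounded degree, and is irreducible and separable modulo $p$. Let $\Delta(x,y)$ be its discriminant, so that $\Delta R\subset\ZZ_{(p)}[x,y,w]$.

For each class $(x_0,y_0)$ modulo $p$, put $\fn=(p,x-x_0,y-y_0)$. If $p\mid\Delta(x_0,y_0)$, we impose the condition $g\in\fn^aR$. It has index $p^{4\binom{a+2}3}$, and there are $O(p)$ such classes.

For the other classes, each root of $m(x_0,y_0,\zeta)$ in $\FF_p$ lifts to a root of $m$ in $\mathcal O=\ZZ_p[[x-x_0,y-y_0]]$. This lift gives a homomorphism $\iota\colon R\to\mathcal O$, and we impose $\iota(g)\in\fn^a\mathcal O$. This condition has index $p^{\binom{a+2}3}$. By the Lang--Weil bound \cite{LW} for $m$, there are at most $p^2+O(p^{3/2})$ such conditions in total. By the uniqueness in Hensel's lemma, evaluation at a point of $S$ over one of these classes factors through one of the $\iota$.

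Let $I$ be the ideal defined by all these conditions. Under $\iota$, the derivations $\xi_1,\xi_2$ become $\iota(f_z)\partial_x$ and $\iota(f_z)\partial_y$. So for both kinds of condition they lower the power of $\fn$ by at most one, and (A) follows.

\emph{Case 2: $[k_i:\FF_p(x,y)]\le3$ for all $i$.} Since $198<202$, the bound \eqref{eq:66} gives $u_i\in A\setminus pA$ with $\fv_i(u_i)>0$, and thus $\fv_i(u_i)\ge1/4$. Then $(u_1\cdots u_r)^4/p$ is integral. So $S$ is the union of the sets $S_i=\{P\in S:\ord_pu_i(P)\ge1\}$.

Fix $i$, put $t=u_i/p$, and let
\[
\Lambda_p=\sum_{0\le j\le D/10}t^jR_{D-10j}\otimes\ZZ_{(p)}.
\]
From $pf_zt\in R\otimes\ZZ_{(p)}$ we get by induction that $(pf_z^2)^{|\alpha|}\xi^\alpha g\in(R\otimes\ZZ_{(p)})[t]$ for $g\in\Lambda_p$. The elements of this ring are $p$-integral on $S_i$.

Since $t\notin A$, one of our valuations $\fv$ has $\fv(t)<0$. Filter $\Lambda_p$ by the submodules $\{g:\fv(g)\ge j\fv(t)\}$ for $j\ge0$. The one with $j=0$ contains $R_D\otimes\ZZ_{(p)}$. For $j\ge1$, consider the elements $t^jh(x,y)$, where $h$ has degree at most $D-10j$ and coefficients in $\{0,\dots,p-1\}$. They have distinct images in the $j$-th graded piece. So the index is at least $p^b$, where
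\[
b=\sum_{1\le j\le D/10}\binom{D-10j+2}2\ge\frac{(D-10)^3}{60}\ge\frac{D^3}{100}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:surface} for $d=4$]
Let $p_0=\exp(1200)$. Let $M$ be the product of the primes $p\ge p_0$ for which (A) fails, and let $\omega$ be their number. By Noether forms \cite[Theorem 2.5]{CDHNV}, we have $M\le B^{O(1)}$, and hence $4^\omega\ll_\varepsilon B^\varepsilon$. Put
\[
D=\lceil c_04^{-\omega}B^{1/2}\rceil,
\]
where $c_0$ is a large absolute constant to be chosen. We may assume that $B^{1/3}\le D\le B$.

Intersecting the subsets from (B), we cover $S$ by at most $4^\omega$ sets $S'$. It suffices to show that each of them satisfies
\begin{equation}\label{eq:goal}
\#S'\ll D^2+DB^{1/2}.
\end{equation}

\emph{Step 1: the auxiliary polynomial.} Let $\mathcal P$ be the set of primes $p_0\le p\le D$ with $p\nmid M$. For $p\in\mathcal P$, let $I_p$ be the ideal from (A) with $a=a_p=\lfloor2D/p\rfloor$. Define a lattice $\Lambda\subset R_D\otimes\QQ$ by its localizations: they are those of $I_p\cap R_D$ at $p\in\mathcal P$, the lattices $\Lambda_p$ at $p\mid M$, and those of $R_D$ elsewhere.

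Put $\Pi=\prod_{p\in\mathcal P}p^{a_p}$ and $\lambda=\sum_{p\in\mathcal P}(\log p)/p$, and give $R_D$ covolume $1$. The estimates of Chebyshev and Mertens yield
\begin{align*}
\log\Pi&=2D\lambda+O(D),\\
\log\operatorname{covol}\Lambda&\le\tfrac43D^3\lambda-\tfrac1{100}D^3\log M+O(D^3),\\
\lambda&\ge\log D-\omega-O(1)\ge\tfrac12\log B+\log c_0-3\omega-O(1).
\end{align*}
The sum of $i+j$ over the basis of $R_D$ is $\frac43D^3+O(D^2)$. By Minkowski's theorem, there is a non-zero $g_0=\sum c_{ijl}x^iy^jz^l\in\Lambda$ with $|c_{ijl}|B^{i+j}\le\rho$ for all $i,j,l$, where
\[
\log\rho\le\tfrac23D\lambda+\tfrac23D\log B-\tfrac1{300}D\log M+O(D).
\]
Since $\log M\ge1200\,\omega$, we can fix $c_0$ so large that
\[
\log(\rho/\Pi)\le D\left(-\tfrac43\log c_0+4\omega-\tfrac1{300}\log M+O(1)\right)\le-D.
\]

Put $g=g_0/\Pi$. For $P\in S'$ put $E_P=Mf_z(P)^2\prod_{p\le D}p$, so that $\log E_P\ll D$. For $|\alpha|\le5D$ we have
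\begin{equation}\label{eq:height}
E_P^{|\alpha|}\,\xi^\alpha g(P)\in\ZZ,\qquad|\xi^\alpha g(P)|\le\exp(-D)\,B^{O(|\alpha|+1)}.
\end{equation}
The first statement is Lemma \ref{lem:dichotomy}. For the second, measure a polynomial by the sum of the absolute values of its terms at $(B,B,Z)$, where $Z=B^{O(1)}$ bounds $|z|$ on $S$. Each $\xi_i$ raises the degree by at most $2$. In the degrees which occur, it multiplies this measure by at most $B^{O(1)}$.

Taking $|\alpha|=0$ in \eqref{eq:height} shows that $g$ vanishes on $S'$.

\emph{Step 2: the components.} Let $\Gamma$ run over the geometric components of $V(f,g)$ which meet $S'$. The function $f_z$ is non-zero on $\Gamma$, so $Y$ is smooth at the generic point of $\Gamma$. Let $\mu_\Gamma$ be the order of $g$ along $\Gamma$. By B\'ezout's theorem, $\sum\mu_\Gamma\deg\Gamma\le4D$.

The components not defined over $\QQ$ contain $O(D^2)$ rational points in total. Those of degree at most $40$ contain $O(DB^{1/2})$ points of $S'$, by \eqref{eq:lowdeg}. So \eqref{eq:goal} follows if every other component satisfies
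\begin{equation}\label{eq:comp}
\#(S'\cap\Gamma)\ll\mu D\deg\Gamma,\qquad\mu=\mu_\Gamma.
\end{equation}

Projection to the $(x,y)$-plane is finite of degree $4$ on the projective closure of $Y$. So the image of such a component $\Gamma$ has degree greater than $10$. Hence the monomials $m_1,\dots,m_{66}$ of degree at most $10$ in $x,y$ are linearly independent on $\Gamma$. In particular $y$ is non-constant on $\Gamma$, so $\xi_1$ is generically transversal to $\Gamma$. It follows that $h=\xi_1^{\mu-1}g$ vanishes on $\Gamma$, while $\xi_1h$ does not.

The derivation $\theta=(\xi_1h)\xi_2-(\xi_2h)\xi_1$ kills $f$ and $h$, and $\theta y=f_z\,\xi_1h$. Therefore
\[
W=f_z\cdot\xi_1h\cdot\det(\theta^{i-1}m_j)_{1\le i,j\le66}
\]
does not vanish identically on $\Gamma$. It has degree $O(D)$, so we may discard its $O(D\deg\Gamma)$ zeros. At the other points $P\in S'\cap\Gamma$, the numerator of $W(P)$ has size at most $\exp(O(\mu D))$, by \eqref{eq:height}. By averaging, there is a prime $q\nmid M$ with $D<q\ll\mu D$ such that $W(P)$ is a $q$-adic unit for at least half of these points. The coefficients of $g$ are $q$-integral, so the three factors of $W(P)$ are then units.

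\emph{Step 3: counting modulo $q$.} Suppose that $66$ of these points, $P_1,\dots,P_{66}$, are congruent modulo $q$. The Jacobian of $(f,h)$ with respect to $(x,z)$ is $-\xi_1h$, a unit at $P_1$. So in this residue class, the equations $f=h=0$ define $x$ and $z$ as series in $y-y(P_1)$ over $\ZZ_q$. On such series $\theta$ acts as a unit times $d/dy$. Thus the matrix formed by the first $66$ Taylor coefficients of the $m_j$ is invertible over $\ZZ_q$. Taking divided differences, we get
\[
\det(m_j(P_i))=\text{unit}\cdot\prod_{i<i'}\bigl(y(P_{i'})-y(P_i)\bigr).
\]
The $y(P_i)$ are distinct, so this is a non-zero integer divisible by $q^{2145}\ge B^{715}$. But its size is at most $66!\,B^{660}$, which is a contradiction for large $B$.

The projection of $\Gamma$ has a primitive equation of degree at most $\deg\Gamma$, and $f$ is monic in $z$. So the integral points of $\Gamma$ occupy at most $4q\deg\Gamma$ classes modulo $q$. This proves \eqref{eq:comp}.
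\end{proof}

\subsection{Counting on lines}

Let $Y\subset\AA^3_\QQ$ be a geometrically irreducible ruled surface of degree $d\ge3$, with ruling $C$. Let $\mathcal L$ be the set of lines of $C$ which contain an integral point of height at most $B$ and have a rational direction of height at most $2B$. A line $\ell\in\mathcal L$ with direction $v_\ell$ has at most $4B/H(v_\ell)$ such points. We therefore estimate
\[
\Sigma=\sum_{\ell\in\mathcal L}\frac1{H(v_\ell)}.
\]

\begin{prop}\label{prop:lines}
Let $B\ge16$. Then
\begin{align*}
\Sigma&\ll d^2&&\text{if }\tau(Y)\ge3,\\
\Sigma&\ll d^2+d\log\log B&&\text{if }\tau(Y)=2,\\
\Sigma&\le B^{O_d(1/\log\log B)}&&\text{if }\tau(Y)=1.
\end{align*}
\end{prop}

In types $1$ and $2$ we must use that few lines contain an integral point. We need two lemmas. The first uses a device similar to those of \cite{SZ,Walk}, and the second uses Rankin's trick.

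\begin{lem}\label{lem:thin}
Let $F\in\QQ[\sigma,\psi]$ be absolutely irreducible, with partial degrees at most $2d$ and $\deg_\psi F\ge2$. Let $3\le U\le U'$. The number of $\sigma\in\QQ$ with $H(\sigma)\le U$ such that $F(\sigma,\psi)=0$ for some $\psi\in\QQ$ with $H(\psi)\le U'$ is $\ll U(d\log U')^{O(1)}$.
\end{lem}

\begin{proof}
Choose a prime $k$ with $2d+\log U'<k\ll d+\log U'$. Map the curve $F=0$ to $\PP^3$ by $(1:\sigma^k:\psi:\sigma^k\psi)$. By Kummer theory, the degree of this map onto its image is $1$ or $k$. It is at most $\deg_\sigma F<k$, so it is $1$. The image thus has degree $k\deg_\psi F+\deg_\sigma F$, which lies between $2k$ and $4dk$. Our points have images of height at most $U^kU'\le(3U)^k$, and $\sigma\mapsto\sigma^k$ is injective on $\QQ$. Now apply Theorem \ref{thm:curves}.
\end{proof}

\begin{lem}\label{lem:div}
Let $m\in\ZZ[s]$ be primitive of degree $k\ge1$, and let $\rho$ be a non-zero integer. Let $y\ge\max(\log|\rho|,100)$ and $\eta=1/\log y$. For $U\ge1$, there are $O(kU^{1-\eta/4})$ integers $|s|\le U$ with $m(s)\mid\rho$.
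\end{lem}

\begin{proof}
The bound is trivial unless $U\ge y^8$, which we assume. For $p\mid\rho$, factor $m=\prod_{i=1}^k(\alpha_is-\beta_i)$ over $\overline\QQ_p$ into primitive factors. Let $\theta_{i,p}$ be an integer $s$ which maximizes $\min(\ord_p(\alpha_is-\beta_i),\ord_p\rho)$. For every integer $s$, this minimum is at most $\ord_p(s-\theta_{i,p})$, because it can be positive only when $\alpha_i$ is a unit. By the Chinese remainder theorem, there are integers $\theta_1,\dots,\theta_k$ such that
\[
m(s)\mid\rho\quad\text{implies}\quad m(s)\ \Big|\ \prod_i\gcd(s-\theta_i,\rho).
\]
We have $|m(s)|\ge U^{k/2}$, except for the $O(kU^{1/2})$ integers within $U^{1/2}$ of a complex root. So it suffices to count, for a fixed $\theta$, the integers $|s|\le U$ with $\gcd(s-\theta,\rho)\ge U^{1/2}$.

At most $2y$ prime powers divide $\rho$. Hence this gcd is divisible by a prime power greater than $U^{1/4}$ for only $O(yU^{3/4})=O(U^{7/8})$ values of $s$. For the other values it has a divisor $b$ with $U^{1/4}<b\le U^{1/2}$. Write $b^\eta=\sum_{b'\mid b}J(b')$, where $J$ is multiplicative and non-negative. The number of these values of $s$ is at most
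\[
U^{-\eta/4}\sum_{b'\mid\rho,\ b'\le U^{1/2}}J(b')\frac{3U}{b'}\le3U^{1-\eta/4}\prod_{p\mid\rho}\Bigl(1+\frac{p^\eta-1}{p-p^\eta}\Bigr).
\]
The logarithm of the product is $\ll\eta\sum_{p\le y}(\log p)/p+y\cdot y^{\eta-1}\ll1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lines}]
Let $E\subset\PP^2$ be the curve of directions, of degree $\tau=\tau(Y)$, and let $e$ be the degree of $C\dashrightarrow E$. The line through $P$ with direction $v$ has Pl\"ucker coordinates $(v:P\times v)$. So this map is a linear projection, and $e\tau\le d$. If $E$ has $b(v)$ branches at $v$, then at most $eb(v)$ lines of $C$ have direction $v$. By the genus formula, $\sum_v(b(v)-1)\le\tau^2$.

Let $\nu(T)$ be the number of directions of height at most $T$ of lines in $\mathcal L$. Then
\begin{equation}\label{eq:dyadic}
\Sigma\ll e\tau^2+e\sum_T\frac{\nu(T)}T,
\end{equation}
where $T$ runs over the powers of $2$ in $[2,4B]$.

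\emph{The case $\tau\ge3$.} Theorem \ref{thm:curves} gives $\nu(T)\ll\tau^2T^{2/3}(\log T)^\kappa$. Hence $\Sigma\ll e\tau^2\le d^2$.

\emph{The case $\tau=2$.} Let $Q$ be a primitive equation of $E$, and put $A=\|Q\|+2$. We may assume that $\nu(2B)\ge5$, so that $A\le B^{O(1)}$ by Cramer's rule. By Theorem \ref{thm:walsh}, for any $T_0\ge2$,
\begin{equation}\label{eq:smallT}
\sum_{T\le T_0}\frac{\nu(T)}T\ll1+A^{-1/5}\log T_0.
\end{equation}

By \cite{Cas}, the conic $E$ has a rational point of height $O(A)$. Projecting from it, we parametrize $E$ by a vector $\mathbf q(s,t)$, the image of $(s^2,st,t^2)$ under a non-singular integral matrix with entries of size $A^{O(1)}$. A point of height at most $T$ then comes from coprime integers $s,t$ of size at most $U=A^{O(1)}T^{1/2}$. We may ignore the one point with $t=0$.

On $C$ we have the function $\sigma=s/t$, of degree $e$. We also have the three coordinates $\psi_i$ of $P\times\mathbf q(\sigma,1)$, of degree at most $d+2e\le2d$. These four functions generate $\QQ(C)$. For a line in $\mathcal L$ we can take $P$ integral, so each $t^2\psi_i$ is an integer of size $B^{O(1)}$. Put $y=c_1d^4\log B$, with $c_1$ a large constant.

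If $e\ge2$, some $\psi_i$ is not in $\QQ(\sigma)$. Lemma \ref{lem:thin} gives $\nu(T)\ll(Ay)^{O(1)}T^{1/2}$. We use this for $T>T_0=(Ay)^{O(1)}$, and \eqref{eq:smallT} otherwise. The sum in \eqref{eq:dyadic} is then $O(\log y)$, so $\Sigma\ll d\log y$, which suffices.

If $e=1$, all $\psi_i$ lie in $\QQ(\sigma)$. They are not all polynomials of degree at most $2$, because $\deg C\ge3$. Exchanging $s$ and $t$ replaces $(\sigma,\psi_i)$ by $(1/\sigma,\psi_i/\sigma^2)$, so we may assume that some $\psi_i$ is not a polynomial. For fixed $t$, write
\[
t^2\psi_i(s/t)=\frac{g(s)}{a\,m(s)}
\]
in lowest terms over $\ZZ$, with $a\in\ZZ$ and $m$ primitive and non-constant. Apply Lemma \ref{lem:cramer} to the graph of this function. Either $O(d^2)$ values of $s$ occur, or $\rho=\Res(m,g)\ne0$ satisfies $\log|\rho|\le y$. Since $m(s)\mid g(s)$ implies $m(s)\mid\rho$, Lemma \ref{lem:div} applies in the second case. Summing over $t$, we obtain
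\[
\nu(T)/T\ll d^2A^{O(1)}T^{-1/(8\log y)}.
\]
Take $\log T_0$ to be a large multiple of $\log y\log(dA)$. The terms with $T>T_0$ then sum to $O(\log y)$. Together with \eqref{eq:smallT} this gives $\Sigma\ll\log d\log y$, which again suffices.

\emph{The case $\tau=1$.} We may assume that $\nu(2B)$ is large in terms of $d$. The line $E$ is then defined by an integral linear form $\lambda$ with coefficients $O(B^2)$. In a reduced basis of $\ZZ^3\cap\ker\lambda$, a direction of height at most $T$ has coprime coordinates $s,t\ll T$. Put $\sigma=s/t$.

The form $\lambda$ is constant on each affine line of $C$, so it defines a rational function $\psi$ on $C$. This function has degree at most $d$, since $\lambda\times(P\times v)=-\psi v$. It is non-constant, since $Y$ is not a plane. On $\mathcal L$ it takes integer values of size $O(B^3)$.

If $\psi\notin\QQ(\sigma)$, Lemma \ref{lem:thin} gives $\nu(T)\ll_dT(\log B)^{O(1)}$. Otherwise $\psi=g(s,t)/m(s,t)$, with coprime integral forms $g,m$ of the same positive degree. By Lemma \ref{lem:cramer}, we may take their coefficients of size $B^{O_d(1)}$. For a line in $\mathcal L$, the integer $m(s,t)$ divides $\Res(m,g)\ne0$. Each divisor arises from $O_d(T)$ pairs $s,t\ll T$. By the divisor bound, $\nu(T)/T\le B^{O_d(1/\log\log B)}$ in both cases. Now use \eqref{eq:dyadic}.
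\end{proof}

\subsection{Proofs of the upper bounds}

In this subsection implied constants may depend on $n$. To keep the factor $d^2$, we must cut with $3$-planes whose direction has height bounded independently of $d$. This is possible because the properties we need are detected by derivatives of bounded order.

Let $u,v_1,v_2,v_3$ be $n$-tuples of indeterminates, and put $\mathbf v=(v_1,v_2,v_3)$. The generic section in Definition \ref{def:type} is the surface
\[
Y_0:\quad f(u+t_1v_1+t_2v_2+t_3v_3)=0
\]
over $\QQ(u,\mathbf v)$. A polynomial in $\QQ[x,\mathbf v]$, where $x=(x_1,\dots,x_n)$, defines a function on $Y_0$. This function is zero if and only if $f$ divides the polynomial.

\begin{proof}[Proof of Theorem \ref{thm:type}]
Let $\tau=\tau(f)\ge1$. Let $\partial_i$ be the derivative in the direction $v_i$, and put $\xi_i=(\partial_3f)\partial_i-(\partial_if)\partial_3$ for $i=1,2$. We construct a polynomial $\Phi(x,\mathbf v)$, not divisible by $f$, of degree $O(d)$ in $x$ and $O(1)$ in $\mathbf v$.

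The scalar products $v_i\cdot x$ are affine coordinates on the generic $3$-plane. As $d\ge4$, the monomials of degree at most $3$ in them are linearly independent on $Y_0$. Let $\Phi_0$ be the product of a non-zero Wronskian of these monomials, of $\partial_3f$, and of $\det(v_i\cdot v_j)$.

Regard $a\xi_1+b\xi_2$ as a vector. Let $Q_2(a,b)$ and $Q_3(a,b)$ be the coefficients of $t^2$ and $t^3$ in $f(x+t(a\xi_1+b\xi_2))$. Where $f=0$ and $\Phi_0\ne0$, their common zeros are the osculating directions in the span of $\mathbf v$. If $\tau=\infty$, then $f\nmid\Res(Q_2,Q_3)$ by Proposition \ref{prop:ruled}, and we put $\Phi=\Phi_0\Res(Q_2,Q_3)$.

Suppose that $\tau<\infty$. Then $Q_2$ and $Q_3$ have exactly one common zero at the generic point of $Y_0$. Write $Q_2=q_0a^2+q_1ab+q_2b^2$. We have $f\nmid q_0$, because the generic point of a generic plane section of $V(f)$ is not a flex. Let $r_1a+r_0$ be the remainder of $q_0^2Q_3(a,1)$ on division by $Q_2(a,1)$.
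\begin{itemize}
\item If $f\nmid r_1$, put $(a_0,b_0)=(-r_0,r_1)$.
\item If $f\mid r_1$, then also $f\mid r_0$. So every zero of $Q_2$ is a common zero, and $f$ divides the discriminant of $Q_2$. Put $(a_0,b_0)=(-q_1,2q_0)$.
\end{itemize}
In both cases, wherever $f=0$ and $\Phi_0q_0b_0\ne0$, the only possible osculating direction in the span of $\mathbf v$ is
\[
a_0\xi_1+b_0\xi_2=w_1v_1+w_2v_2+w_3v_3,
\]
where the $w_i$ are polynomials in $x$ and $\mathbf v$. The line with this direction lies on $V(f)$, since this holds generically.

The map $(w_1:w_2:w_3)$ sends $Y_0$ onto a dense subset of a curve of degree $\tau$. So the following functions are linearly independent on $Y_0$: two of the $w_i$ if $\tau=1$, all three if $\tau=2$, and the six products $w_iw_j$ if $\tau\ge3$. Let $\Phi_1$ be a non-zero Wronskian of them, and put $\Phi=\Phi_0q_0b_0\Phi_1$.

Choose a point $x\in V(f)(\overline\QQ)$ at which $\Phi(x,\cdot)$ is not the zero polynomial. Its degree is bounded, so it is non-zero at some integral $\mathbf v$ with entries $O(1)$. Fix this $\mathbf v$, and let $V$ be its span. Then $f\nmid\Phi(\cdot,\mathbf v)$. By \eqref{eq:SZ}, the points with $\Phi=0$ contribute $O(d^2B^{n-2})$ to $\Na(f,B)$.

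The other points lie on $O(B^{n-3})$ translates of $V$. On each translate, a basis of $V\cap\ZZ^n$ identifies them with points of $\ZZ^3$ of height at most $B'$, where $16\le B'\ll B$. Such a point $P$ is a smooth rational point of the section. So it lies on a single component $Y$, which is geometrically irreducible and occurs with multiplicity one. Since $\Phi(P)\ne0$, the construction shows that
\[
\deg Y\ge4,\qquad\tau(Y)\ge\min(\tau,3).
\]
It also shows that either no line osculates $Y$ at $P$, or $Y$ is ruled and the only such line belongs to its ruling.

By Proposition \ref{prop:surface}, the component $Y$ therefore contributes $O(B(\deg Y)^2+B\Sigma)$. Here $\Sigma$ is the sum attached to $Y$ and $B'$ if $Y$ is ruled, and is zero otherwise. We apply Proposition \ref{prop:lines}, sum over the components using $\sum\deg Y\le d$, and then sum over the translates.
\end{proof}

It remains to relate the type to the conditions of Theorem \ref{thm:main}.

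\begin{lem}\label{lem:type}
Let $f\in\QQ[x_1,\dots,x_n]$ be absolutely irreducible and NCC, of degree $d\ge3$. Then $\tau(f)\ge1$. If $\tau(f)$ is finite, then $f_d$ has an absolutely irreducible factor of degree $\tau(f)$ defined over $\QQ$, and its other absolutely irreducible factors are linear.
\end{lem}

\begin{proof}
Consider the restriction of forms to the span of the generic $\mathbf v$. Absolutely irreducible forms stay absolutely irreducible, by Bertini's theorem. Non-proportional forms stay non-proportional, and three independent linear forms stay independent.

Suppose that $\tau(f)=0$, so that $Y_0$ is a cylinder. Then the three partial derivatives of its equation are linearly dependent. This is a closed condition, so it persists at $u=0$. Hence $f(\sum t_iv_i)$ is a polynomial in two linear forms in $t$, and its homogeneous parts split into linear forms from their span. By the first paragraph, the homogeneous parts of $f$ split over $\overline\QQ$ into linear forms which span a space of dimension at most $2$. This space is Galois stable, so $f$ is not NCC.

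Now let $1\le\tau(f)<\infty$. The ruling covers the projective closure of $Y_0$, and only finitely many of its lines lie at infinity. So the curve $f_d(\sum t_iv_i)=0$ is the union of the curve of directions and finitely many lines. The curve of directions comes from a unique absolutely irreducible factor of $f_d$. As the curve is defined over $\QQ(u,\mathbf v)$, this factor is Galois invariant up to a scalar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $f$ is not absolutely irreducible, each of its rational zeros lies on all the conjugate components and is therefore singular. Then \eqref{eq:SZ}, applied to a non-zero partial derivative, gives $\Na(f,B)\ll d^2B^{n-2}$.

Otherwise Lemma \ref{lem:type} shows that $\tau(f)\ge1$, and that $\tau(f)>r$ if $f_d$ is $r$-irreducible. Theorem \ref{thm:type} now gives the three bounds.
\end{proof}

\section{Lower bounds}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
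It suffices to treat $n=3$, since each unused variable multiplies the count by at least $B$. Each polynomial below has degree one in some variable, with coprime coefficients, and is therefore absolutely irreducible. In (1) and (2) it is NCC because $f_d$ has a non-linear absolutely irreducible factor.

(1) This is a variant of the grid construction of \cite[Section 6]{CCDN}. Take
\[
f=z\prod_{i=1}^{d-1}(x-i)+\prod_{j=1}^d(y-j).
\]
The form $f_d=x^{d-1}z+y^d$ is absolutely irreducible. The surface contains the $d(d-1)$ lines $x=i$, $y=j$, and each has at least $B$ integral points of height at most $B$.

(2) Let $m(x,y)=x^{d-2}+2y^{d-2}$ and $T=(\log B)^{1/3}$. Let $M$ be the product of the $m(s,t)$ over the coprime pairs $1\le t\le s\le T$. Then $M\le(3T^d)^{T^2}$, so $MT\le B/2$ for large $B$. Take
\[
f=(y^2-xz)\,m(x,y)-My^{d-1}.
\]
The form $f_d=(y^2-xz)m$ is $1$-irreducible, since $m$ is irreducible over $\QQ$ of degree at least $2$.

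For each pair $(s,t)$ as above, $\beta=Mt^{d-1}/m(s,t)$ is an integer in $[0,B/2]$. Let $k$ be an integer with $1\le k\le B/(2s)$ and $kt^2\equiv\beta\pmod s$. Then
\[
\bigl(ks,\ kt,\ (kt^2-\beta)/s\bigr)
\]
is an integral zero of $f$ of height at most $B$. There are at least $B/(4s^2)$ choices of $k$, and all these points are distinct. With Euler's function $\varphi$, we get
\[
\Na(f,B)\gg B\sum_{s\le T}\frac{\varphi(s)}{s^2}\gg B\log\log B.
\]

(3) Let $M$ be the product of the first $\omega$ primes, where $\omega$ is maximal subject to $M^d\le B/2$. Then $\omega\gg_d\log B/\log\log B$ for large $B$. Take
\[
f=z^d-yz+Mx.
\]
Its three partial derivatives are linearly independent, so $f$ is NCC. Let $s\mid M$, let $1\le t\le s$ be coprime to $s$, and put $z=Mt/s$. For $1\le k\le B/(2s)$, the point $(kt,\,ks+z^{d-1},\,z)$ is an integral zero of $f$ of height at most $B$. These points are distinct, so
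\[
\Na(f,B)\ge\frac B4\sum_{s\mid M}\frac{\varphi(s)}s=\frac B4\prod_{p\mid M}\Bigl(2-\frac1p\Bigr)\ge\frac B4\Bigl(\frac32\Bigr)^{\omega}.\qedhere
\]
\end{proof}

\begin{thebibliography}{CDHNV25}

\bibitem[BCK25]{BCK} G. Binyamini, R. Cluckers and F. Kato, \emph{Sharp bounds for the number of rational points on algebraic curves and dimension growth, over all global fields}, Proc. Lond. Math. Soc. (2025), arXiv:2401.03982.

\bibitem[BCN24]{BCN} G. Binyamini, R. Cluckers and D. Novikov, \emph{Bounds for rational points on algebraic curves, optimal in the degree, and dimension growth}, Int. Math. Res. Not. IMRN (2024), arXiv:2302.04209.

\bibitem[BHS06]{BHS} T. D. Browning, D. R. Heath-Brown and P. Salberger, \emph{Counting rational points on algebraic varieties}, Duke Math. J. \textbf{132} (2006), 545--578.

\bibitem[Cas55]{Cas} J. W. S. Cassels, \emph{Bounds for the least solutions of homogeneous quadratic equations}, Proc. Cambridge Philos. Soc. \textbf{51} (1955), 262--264.

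\bibitem[CCDN20]{CCDN} W. Castryck, R. Cluckers, P. Dittmann and K. H. Nguyen, \emph{The dimension growth conjecture, polynomial in the degree and without logarithmic factors}, Algebra Number Theory \textbf{14} (2020), 2261--2294.

\bibitem[CDHNV25]{CDHNV} R. Cluckers, P. D\`ebes, Y. I. Hendel, K. H. Nguyen and F. Vermeulen, \emph{Improvements on dimension growth results and effective Hilbert's irreducibility theorem}, Forum Math. Sigma \textbf{13} (2025), arXiv:2311.16871.

\bibitem[CG24]{CG} R. Cluckers and I. Glazer, \emph{Eventual tightness of projective dimension growth bounds: quadratic in the degree}, arXiv:2409.08776.

\bibitem[Deh26]{Deh} L. Dehennin, \emph{Improved, sublinear projective Schwartz--Zippel and (sub)quadratic dimension growth bounds in arbitrary codimension}, arXiv:2602.23942.

\bibitem[GK15]{GK} L. Guth and N. H. Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann. of Math. (2) \textbf{181} (2015), 155--190.

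\bibitem[HB97]{HB97} D. R. Heath-Brown, \emph{The density of rational points on cubic surfaces}, Acta Arith. \textbf{79} (1997), 17--30.

\bibitem[HB02]{HB02} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. (2) \textbf{155} (2002), 553--595.

\bibitem[HL26]{HL} J. Huang and C. Liu, \emph{The dimension growth conjecture in degree three}, arXiv:2612.12301.

\bibitem[Kol15]{Kol} J. Koll\'ar, \emph{Szemer\'edi--Trotter-type theorems in dimension 3}, Adv. Math. \textbf{271} (2015), 30--61.

\bibitem[LW54]{LW} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

\bibitem[Sal23]{Sal} P. Salberger, \emph{Counting rational points on projective varieties}, Proc. Lond. Math. Soc. (3) \textbf{126} (2023), 1092--1133.

\bibitem[SZ95]{SZ} A. Schinzel and U. Zannier, \emph{The least admissible value of the parameter in Hilbert's irreducibility theorem}, Acta Arith. \textbf{69} (1995), 293--302.

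\bibitem[Ver24]{Ver} F. Vermeulen, \emph{Dimension growth for affine varieties}, Int. Math. Res. Not. IMRN (2024), arXiv:2311.05433.

\bibitem[Wal05]{Walk} Y. Walkowiak, \emph{Th\'eor\`eme d'irr\'eductibilit\'e de Hilbert effectif}, Acta Arith. \textbf{116} (2005), 343--362.

\bibitem[Wal15]{Wal} M. N. Walsh, \emph{Bounded rational points on curves}, Int. Math. Res. Not. IMRN (2015), 5644--5658.

\end{thebibliography}

\end{document}
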